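\documentclass{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
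\newcommand{\nm}[1]{\lVert #1\rVert}
\newcommand{\ncint}{{\int\!\!\!\!\!\!-}\,}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Uniformisation of noncommutative spin surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 58B34, Secondary 46L87, 46L55}
\keywords{Noncommutative geometry, Real spectral triple, Reconstruction theorem, Noncommutative torus, Margulis lemma}

\begin{abstract}
We prove a reconstruction theorem for two-dimensional real spectral triples that assumes neither commutativity nor symmetry. A connected such triple satisfying finiteness, spinor multiplicity, centrality and closedness is either almost-commutative over a spin orbifold, or the quotient by a finite cyclic group of a flat matrix bundle over an irrational noncommutative torus. The proof rests on a structure theorem valid in every dimension: a parallelisable real spectral triple fibres over a closed manifold, and its fibres have trivial centre and are modelled on a nilpotent Lie algebra.
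\end{abstract}

\maketitle

Connes's axioms for real spectral triples~\cite{Con96} were written down for arbitrary algebras, as a definition of noncommutative spin manifold. The theorems that identify their models, however, start from an algebra that is commutative or close to it. Connes treats commutative algebras~\cite{Con13}. \'Ca\'ci\'c treats algebras finite over a central subalgebra~\cite{Ca12}, recovers that subalgebra from a real structure~\cite{Ca13}, and treats Connes--Landi deformations, with the group action and the deformation parameter supplied as data~\cite{Ca14}. Paschke--Sitarz determine the equivariant real spectral triples on a noncommutative torus, so that algebra and symmetry are both given in advance~\cite{PS}. These results leave open what else the axioms allow. Could there be, say, a noncommutative sphere or a noncommutative surface of genus two whose algebra is simple? Hawkins's obstructions at the level of Poisson brackets~\cite{Ha} suggest not, but they concern only deformations of a given manifold.

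In this paper, we determine the models in dimension two. By a \emph{noncommutative spin surface} we mean a connected real spectral triple of metric and $KO$-dimension $2$ that satisfies finiteness, absolute continuity and closedness, has the multiplicity of a spinor bundle, and has the same left and right action of its centre (Def.~\ref{surface}). Neither regularity nor orientability is assumed.

\begin{thmA}
A noncommutative spin surface is of one of the following two types.
\begin{enumerate}
\item[(I)] It is the spectral triple of a closed Riemannian spin $2$-orbifold, twisted by a flat bundle of matrix algebras.
\item[(II)] It is the quotient by a finite cyclic group of a flat spectral triple on the algebra $M_k(\bC)\otimes C^\infty(\bT^2_\theta)$, with $\theta$ irrational.
\end{enumerate}
\end{thmA}

Thus the irrational rotation algebra, with its smooth structure and its torus action, can be extracted from the axioms. The real structure enters the proof by allowing us to build a frame bundle, on which $D$ gives rise to three derivations. We then apply the following result, which holds in every dimension; the \emph{framed algebras} in it are the algebras of parallelisable real spectral triples (Def.~\ref{framed}).

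\begin{thmB}
The centre of a connected $n$-dimensional framed algebra is $C^\infty(Y)$ for a closed manifold $Y$ of dimension $r\le n$, and the algebra consists of the smooth sections of a locally trivial bundle over $Y$. The fibre is an $(n-r)$-dimensional framed algebra with trivial centre, whose frame spans a \emph{nilpotent} Lie algebra modulo inner derivations.
\end{thmB}

The main point is nilpotency. It says that the noncommutative directions of a spectral triple behave like the collapsed directions of a manifold of bounded curvature~\cite{Gr}. Its proof adapts Zassenhaus's commutator argument~\cite{Za}, with almost central elements of high frequency in the place of short loops. For compact groups, the question of which groups act ergodically on factors goes back to H{\o}egh-Krohn--Landstad--St{\o}rmer~\cite{HLS}, and Wassermann settled it for $SU(2)$~\cite{Wa}. Here no compact group is available, since a surface of higher genus leads to $\mathfrak{sl}_2(\bR)$. The fibration in Theorem~B is an analogue of Molino's for transversally parallelisable foliations~\cite{Mo}.

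Two limits of these results should be stated. Above dimension two we assume the frame rather than derive it. Also, closedness is not stable under inner fluctuations of the metric. If it holds only up to a curvature term, we still prove that a surface is almost-commutative or flat, but we do not identify the algebra in the flat case.

\section{Preliminaries}

We first fix conventions, and then develop the calculus on framed algebras. Algebras are complex and unital, and $C$, $c$ denote positive constants that may change from line to line.

\subsection{Real spectral triples}

We follow the terminology of~\cite{Ca13}. A real spectral triple $(A,H,D,J)$ is understood to satisfy the conditions of order zero and one: the right action $\xi a:=Ja^\ast J^{-1}\xi$ commutes with $A$ and with $[D,A]$. We write
\[
H^\infty:=\textstyle\bigcap_k\dom D^k,\qquad \tilde A_J:=\{a\in A\mid Ja^\ast J^{-1}=a\}.
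\]
In $KO$-dimension $2$ there is a grading $\gamma$, with eigenspaces $H^\pm$, and one has $J^2=-1$, $JD=DJ$ and $J\gamma=-\gamma J$.

\subsection{Framed algebras}

Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$. We write $\ip{x,y}=\tau(x^\ast y)$, $\nm{x}_2$ for the norm of $L^2(M)$, and $\nm{x}$ for the operator norm.

\begin{definition}\label{framed}
Let $\cP\subset M$ be a weakly dense $\ast$-subalgebra with centre $Z$, and let $X_1,\dots,X_n$ be $\ast$-derivations of $\cP$. Let $\fL$ be the space of derivations $\sum f_jX_j+\ad a$ with $f_j=f_j^\ast\in Z$ and $a=-a^\ast\in\cP$. We call $\cP$ a \emph{framed algebra} if the following hold:
\begin{enumerate}
\item {\bf Invariance}: $\tau\circ X_j=0$ for all $j$.
\item {\bf Involutivity}: $[X_i,X_j]\in\fL$ for all $i,j$.
\item {\bf Finiteness}: $\Delta:=-\sum X_j^2$ is essentially self-adjoint on $\cP\subset L^2(M)$, and $\cP=\bigcap_k\dom\Delta^k$.
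\item {\bf Summability}: The rank $N(R)$ of the spectral projection of $\Delta$ for $[0,R^2]$ is bounded by a polynomial in $R$.
\end{enumerate}
We call $\cP$ \emph{connected} if $\ker\Delta=\bC$, and \emph{$n$-dimensional} if $\limsup_{R\to\infty}R^{-n}N(R)>0$.
\end{definition}

As in~\cite{GG}, the spinor module $S$ of $\bR^n$ turns a framed algebra into a real spectral triple on $L^2(M)\otimes S$, with $D=\sum X_j\otimes\gamma_j$ and with $J$ the product of $x\mapsto x^\ast$ and the charge conjugation. We call such triples \emph{parallelisable}.

\begin{example}
The smooth functions on the orthonormal frame bundle of a closed Riemannian manifold form a framed algebra. So do the sections of any bundle of matrix algebras with $\ast$-connection over this frame bundle, the noncommutative tori, and Rieffel's quantum Heisenberg manifolds~\cite{Ri}. The last have trivial centre for generic parameters, so ``nilpotent'' cannot be replaced by ``abelian'' in Theorem~B.
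\end{example}

Write $X_I=X_{i_1}\cdots X_{i_l}$. A \emph{differential operator of order $\le k$} is a sum of maps $x\mapsto aX_I(x)b$ with $a,b\in\cP$ and $|I|\le k$. By involutivity, taking the commutator with an element of $\fL$ does not raise the order. Hence $\sum_{|I|=k}X_I^\ast X_I-\Delta^k$ has order $\le2k-1$, and integration by parts and induction give
\begin{equation}\label{sob}
\nm{x}_{(k)}^2:=\ip{x,(1+\Delta)^kx}\asymp\sum_{|I|\le k}\nm{X_Ix}_2^2,\qquad x\in\cP.
\end{equation}
This uses only conditions (1) and (2). Let $H^k$ be the completion of $\cP$ for $\nm{\cdot}_{(k)}$. By (3) and the closed graph theorem, $\nm{x}\le C\nm{x}_{(k)}$ for some $k$. So $\cP$ is a Fr\'echet algebra, nuclear by (4), whose topology is also defined by the seminorms $\nm{X_Ix}$. In particular, it is stable under holomorphic and smooth functional calculus. We fix an orthonormal basis of self-adjoint eigenvectors $e_1,e_2,\dots$ of $\Delta$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$.

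\begin{remark}\label{change}
Suppose that $X'_1,\dots,X'_l\in\fL$ generate $\fL$ over $Z$ modulo inner derivations, and let $\Delta'=\sum X_j'^\ast X'_j$. The proof of Eq.~\ref{sob} applies to $(1-s)\Delta+s\Delta'$, uniformly in $s\in[0,1]$. By the continuity method, $1+\Delta':H^{k+2}\to H^k$ is an isomorphism for all $k$. Thus $\Delta'$ also satisfies (3), and by the min-max principle its counting function lies between $N(cR)$ and $N(CR)$ for large $R$.
\end{remark}

\subsection{Flows and smoothing operators}

As in~\cite{Con13}, we need to exponentiate derivations. In the present setting an energy estimate suffices.

\begin{lemma}\label{flow}
Let $V_1,\dots,V_l\in\fL$. Then there are $\ast$-automorphisms $\beta_t=\exp\sum t_iV_i$ of $\cP$, for $t\in\bR^l$, which are bounded on each $H^k$ locally uniformly in $t$, and such that $t\mapsto\beta_tx$ is smooth for $x\in\cP$. Moreover,
\[
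\partial_i\beta_t=\Bigl(\int_0^1\beta_{st}V_i\beta_{st}^{-1}\,ds\Bigr)\beta_t,\qquad
\beta_tX_j\beta_t^{-1}=\sum_ka_{jk}(t)X_k+\ad b_j(t),
\]
where $a_{jk}(t)\in Z$ and $b_j(t)\in\cP$ are smooth in $t$, and $a_{jk}(0)=\delta_{jk}$.
\end{lemma}

\begin{proof}
For $V\in\fL$, the operator $V^\ast(1+\Delta)^k+(1+\Delta)^kV$ has order $\le2k$. Hence $|\operatorname{Re}\ip{x,Vx}_{(k)}|\le C_k\nm{x}_{(k)}^2$. The compressions of $V$ by the spectral projections of $\Delta$ obey the same bounds, so their flows have norm at most $e^{C_k|s|}$ on $H^k$. By compactness, a subsequence of their orbits converges to a solution of $\dot x=Vx$ in $\cP$ with any given initial value. The bound for $k=0$ gives uniqueness, and uniqueness shows that $e^{sV}$ is a $\ast$-automorphism. Duhamel's formula gives smoothness in $t$ and the first identity.

Now write $[V,X_j]=\sum f_{jk}X_k+\ad g_j$. The derivations $\xi_j(s)=e^{sV}X_je^{-sV}$ satisfy $\dot\xi_j=\sum e^{sV}(f_{jk})\xi_k+\ad e^{sV}(g_j)$. Solving this linear equation by iteration gives the second identity.
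\end{proof}

The automorphisms $\alpha_t:=\exp\sum t_jX_j$ preserve $\tau$. By Lem.~\ref{flow}, there is a ball $O\subset\bR^n$ about $0$, of radius at most $1/2$, such that for $t\in2O$,
\begin{equation}\label{mc}
X_j\alpha_t=\sum_km_{jk}(t)\,\partial_k\alpha_t+\ad(b'_j(t))\,\alpha_t,\qquad m_{jk}(0)=\delta_{jk},
\end{equation}
with $m_{jk}(t)\in Z$ and $b'_j(t)\in\cP$ smooth. For $f\in C_c^\infty(2O)$, put $U(f):=\int f(t)\alpha_t\,dt$.

Consider the finite sums of operators $x\mapsto\int\phi(t)\alpha_t(x)\psi(t)\,dt$ with $\phi,\psi\in C_c^\infty(2O,\cP)$. They are bounded on $L^2(M)$. By Lem.~\ref{flow}, Eq.~\ref{mc} and integration by parts, they are stable under composition with $X_j$ on either side. So $(1+\Delta)^kU(f)(1+\Delta)^k$ is bounded for all $k$, and therefore
\begin{equation}\label{kernel}
U(f)x=\sum_j\tau(e_jx)\,U(f)e_j,\qquad \sum_j\nm{e_j}\,\nm{U(f)e_j}_{(k)}<\infty\quad\text{for all }k.
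\end{equation}

Write $P=-i(X_1,\dots,X_n)$, so that $\nm{\alpha_tx-x}_2\le|t|\nm{Px}_2$. Fix a probability density $f_1\in C_c^\infty(O)$, and put $f_R(t)=R^nf_1(Rt)$ for $R\ge1$. Then
\begin{equation}\label{moll}
\nm{f_R}_2^2=CR^n,\qquad \tfrac12\le\nm{U(f_R)e_j}_2\le1\quad\text{for }j\le N(R).
\end{equation}
The next lemma replaces the multiplicity bound of~\cite{HLS} for compact groups.

\begin{lemma}\label{bessel}
For $f\in C_c^\infty(O)$, let $x_j=U(f)e_j$. Then all partial sums of $\sum x_jx_j^\ast$ and of $\sum x_j^\ast x_j$ are at most $C\nm{f}_2^2$. In particular, $\nm{U(f)}_{HS}\le C\nm{f}_2$ and $N(R)=O(R^n)$.
\end{lemma}

\begin{proof}
Fix $0\le\phi\in C_c^\infty(2O)$ equal to $1$ on $O$. For finitely many $c_i\in L^2(M)$, Eq.~\ref{kernel} gives
\[
\int\phi(t)\Bigl\lVert\sum_i\alpha_t(e_i)c_i\Bigr\rVert_2^2dt
=\sum_j\sum_{i,l}\ip{e_i,e_le_j}\ip{c_i,(U(\phi)e_j)c_l}\le C\sum_i\nm{c_i}_2^2,
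\]
because the $j$th term is the expectation, in the vector $\sum e_i\otimes c_i$, of an operator of norm $\nm{e_j}\nm{U(\phi)e_j}$. By Cauchy--Schwarz, $\nm{\sum x_ic_i}_2^2\le C\nm{f}_2^2\sum\nm{c_i}_2^2$. This is the bound on $\sum x_jx_j^\ast$, and replacing $f$ by $\bar f$ gives the other bound. For the last assertions, apply $\tau$ and use Eq.~\ref{moll}.
\end{proof}

\section{Reconstruction of parallelisable spectral triples}

We now prove Theorem~B, beginning with the case furthest from the almost-commutative one.

\subsection{Trivial centre}

Throughout this subsection, $\cP$ is an $n$-dimensional framed algebra with $Z=\bC$. If $x\in L^2(M)$ commutes with $\cP$, then $U(f_R)x\in Z$ tends to $x$, so $x$ is a scalar. In particular, $M$ is a factor.

Let $\fg$ be the Lie algebra $\fL$ modulo inner derivations. The $X_j$ form a basis of $\fg$. Otherwise $n-1$ of them would be a frame by Rem.~\ref{change}, and Lem.~\ref{bessel} would give $N(R)=O(R^{n-1})$. We use this basis to identify $\fg$ and $\fg^\ast$ with $\bR^n$.

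\begin{theorem}\label{margulis}
The Lie algebra $\fg$ is nilpotent.
\end{theorem}

Suppose that it is not. For the coadjoint action, define $W_0=0$ and $W_{k+1}=\{\xi\in\fg^\ast\mid\fg\,\xi\subset W_k\}$. Then $W:=W_n$ is a proper subspace of $\fg^\ast$, and no non-zero vector of $\fg^\ast/W$ is annihilated by $\fg$. Let $p(\xi)$ be the distance from $\xi$ to $W$. Writing $t\cdot\xi:=\xi\circ e^{-\ad t}$, we have by Lem.~\ref{flow} that
\begin{equation}\label{coad}
\nm{(P-t\cdot\xi)\alpha_tx}_2\le C\bigl(\nm{(P-\xi)x}_2+\nm{x}_2\bigr),\qquad t\in O.
\end{equation}

To measure how far $x$ is from being central, choose $\ell$ so large that the series $\sum_j(1+\lambda_j)^{-\ell}(\nm{e_j}^2+\sum_k\nm{X_ke_j}^2)$ converges, and put
\[
q(x)^2:=\sum_j(1+\lambda_j)^{-\ell}\nm{[e_j,x]}_2^2.
\]
Then $q(x)$ is the Hilbert--Schmidt norm of the map $a\mapsto[a,x]$ from $H^\ell$ to $L^2(M)$. Hence $q(\alpha_tx)\le Cq(x)$ for $t\in O$.

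We call $(x,\xi)\in\cP\times\fg^\ast$ a \emph{wave} if $\nm{x}_2=1$ and $\nm{(P-\xi)x}_2\le p(\xi)^{3/4}$. We shall construct almost central waves of high frequency, and then lower their frequency at little cost in $q$. Both steps use a windowed Fourier transform.

\begin{lemma}\label{window}
Fix $\chi\in C_c^\infty(O)$ with $\nm{\chi}_2=1$. For $x\in H^1$, $0<s\le1$ and $\zeta\in\fg^\ast$, let
\[
x_\zeta:=(2\pi s)^{-n/2}\int\chi(t/s)e^{-i\zeta(t)}\alpha_t(x)\,dt\in\cP,\qquad E:=s^{-2}\nm{x}_2^2+s^2\nm{Px}_2^2.
\]
Then, for every $\xi\in\fg^\ast$,
\begin{gather*}
\int\nm{x_\zeta}_2^2\,d\zeta=\nm{x}_2^2,\qquad\int q(x_\zeta)^2\,d\zeta\le Cq(x)^2,\qquad\int\nm{(P-\zeta)x_\zeta}_2^2\,d\zeta\le CE,\\
\int|\zeta-\xi|^2\nm{x_\zeta}_2^2\,d\zeta\le C\bigl(E+\nm{(P-\xi)x}_2^2\bigr).
\end{gather*}
\end{lemma}

\begin{proof}
The first two formulae are Plancherel's theorem for the Hilbert seminorms $\nm{\cdot}_2$ and $q$. For $t\in sO$, Lem.~\ref{flow} shows that both $P\alpha_tx$ and $\alpha_tPx$ differ from $-i\partial_t\alpha_tx$ by $O(s\nm{Px}_2+\nm{x}_2)$. So the last two follow from Plancherel's theorem as well, the term $s^{-2}\nm{x}_2^2$ accounting for the derivative of $\chi(t/s)$.
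\end{proof}

The first step is an analogue of Dirichlet's box principle.

\begin{lemma}\label{box}
For some $\eps>0$, there are waves $(x,\xi)$ with $p(\xi)$ arbitrarily large and $q(x)\le p(\xi)^{-\eps}$.
\end{lemma}

\begin{proof}
First, let $a_j=e_j/(2\nm{e_j})$ and $u_j=a_j+i(1-a_j^2)^{1/2}$. Let $w$ be the random unitary that equals each of $u_j$ and $u_j^\ast$ with probability $c(1+\lambda_j)^{-\ell}\nm{e_j}^2$, and equals $1$ with the remaining probability, which we take to be at least $1/2$. Then $\bE\nm{X_kw}<\infty$. The operator $\Phi y:=\bE\,wyw^\ast$ on $L^2(M)$ satisfies $0\le\Phi\le1$, and
\begin{equation}\label{phi}
q(y)^2\le C\ip{y,(1-\Phi)y},\qquad\nm{P\Phi^my}_2\le\nm{Py}_2+Cm\nm{y}_2.
\end{equation}
The first inequality holds because $2\ip{y,(1-\Phi)y}=\bE\nm{[w,y]}_2^2$ and $a_j=\operatorname{Re}u_j$.

Next, let $R\to\infty$ along a sequence with $N(R)\ge cR^n$. Let $x=\alpha_tU(f_R)e_j$, where $j$ is uniform in $\{1,\dots,N(R)\}$ and $t$ is independent with density $f_1$. Then $\tfrac12\le\nm{x}_2\le1$ and $\nm{Px}_2\le CR$. By Bessel's inequality, $\bE|\ip{v,x}|^2\le CR^{-n}\nm{v}_2^2$ for all $v$. By Lem.~\ref{bessel}, $b:=\bE\,xx^\ast$ and $\bE\,x^\ast x$ are at most $C$. Moreover $\nm{X_kb}\le C$, since $b$ is the image under $U(f_1)$ of an element of bounded norm. Let $x'$ be an independent copy of $x$, and put $y=xx'^\ast$. By the Leibniz rule and the identity $\ip{v,y}=\ip{vx',x}$,
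\begin{equation}\label{ybounds}
\bE\nm{y}_2^2\le C,\qquad\bE\nm{Py}_2^2\le CR^2,\qquad\bE|\ip{v,y}|^2\le CR^{-n}\nm{v}_2^2.
\end{equation}

We claim that, uniformly in $R$,
\begin{equation}\label{return}
\sigma_m:=\bE\nm{\Phi^my}_2^2\ge cm^{-n},\qquad m\ge1.
\end{equation}
Let $g$, $g'$ be independent products of $m$ independent copies of $w$. Put $h=g^\ast g'$ and $\Psi(a)=\bE\,x^\ast ax$. Then
\[
\sigma_m=\bE\,\tau(x^\ast hx\,x'^\ast h^\ast x')=\bE\nm{\Psi(h)}_2^2\ge\bE|\tau(hb)|^2=\nm{\rho}_{HS}^2,
\]
where $\rho=\bE\,|v\rangle\langle v|$ and $v=gb^{1/2}$. We have $\nm{v}_2\ge1/2$. Since
\[
\nm{\alpha_t(b)^{1/2}-b^{1/2}}\le\nm{\alpha_t(b)-b}^{1/2},
\]
we also have $\bE\nm{\alpha_tv-v}_2\le C(m|t|+|t|^{1/2})$. So, for a large constant $K$, we get $\bE\nm{U(f_{Km})v-v}_2\le1/4$, and hence $|\Tr(\rho\,U(f_{Km}))|\ge1/8$. As $\nm{U(f_{Km})}_{HS}^2\le Cm^n$, Eq.~\ref{return} follows by Cauchy--Schwarz.

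Finally, let $m=\lfloor R^{1/(20n^2)}\rfloor$ and $z=\Phi^my$. Splitting the spectrum of $1-\Phi$ at $m^{-1/2}$ gives
\[
\bE\,q(z)^2\le Cm^{-1/2}\sigma_m+Ce^{-\sqrt m}\le Cm^{-1/2}\sigma_m.
\]
By Eq.~\ref{phi}, the bounds of Eq.~\ref{ybounds} hold for $z$ too. Apply Lem.~\ref{window} with $s=R^{-1/2}$, and give the pair $(z,\zeta)$ the probability law $\sigma_m^{-1}\bE\nm{z_\zeta}_2^2\,d\zeta$. Put $\tilde z=z_\zeta/\nm{z_\zeta}_2$. By Eq.~\ref{return} and Markov's inequality, with probability tending to $1$,
\[
q(\tilde z)^2\le m^{-1/4},\qquad\nm{(P-\zeta)\tilde z}_2^2\le Rm^{n+1},\qquad|\zeta|\le Rm^n.
\]
For fixed $\zeta$, the map $z\mapsto z_\zeta$ has Hilbert--Schmidt norm at most $C$, by Lem.~\ref{bessel}. By the last bound of Eq.~\ref{ybounds}, the law of $\zeta$ therefore has density at most $CR^{-n}m^n$. So the event that $|\zeta|\le Rm^n$ and $p(\zeta)\le R^{9/10}$ has probability at most $Cm^{n^2}R^{-1/10}$, which tends to $0$. Any outcome that satisfies the three displayed bounds and $p(\zeta)>R^{9/10}$ is a wave of the required kind, because then $Rm^{n+1}\le p(\zeta)^{3/2}$ and $p(\zeta)\le R^2$.
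\end{proof}

For the second step we multiply translates of a wave, and we must know that the product does not vanish. This is where the triviality of the centre is used.

\begin{lemma}\label{equi}
Let $\phi\in C_c^\infty(O)$ be a probability density. Then there is $\eta>0$ such that $\nm{U(\phi)(x^\ast x)-1}\le1/2$ for all $x\in\cP$ with $\nm{x}_2=1$ and $q(x)\le\eta$.
\end{lemma}

\begin{proof}
Let $x_k$ be unit vectors with $q(x_k)\to0$. Along a subsequence, the states $a\mapsto\tau(ax_k^\ast x_k)$ converge on $\cP$ to a state $\sigma$. It is a trace, since $\nm{[a,x_k]}_2\to0$ for all $a\in\cP$. By Eq.~\ref{kernel}, $U(\phi)(x_k^\ast x_k)$ converges in $\cP$ to an element $b$ with $\tau(ab)=\int\phi(t)\sigma(\alpha_{-t}a)\,dt$. The right side is a tracial state, so $b$ is central and $\tau(b)=1$. Hence $b=1$.
\end{proof}

\begin{lemma}\label{descent}
There is a constant $C_0$ such that, for every small $\delta>0$, there are $\eta,p_0,c_\delta>0$ with the following property. If $(x,\xi)$ is a wave with $q(x)\le\eta$ and $p(\xi)\ge p_0$, then there is a wave $(x',\xi')$ with
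\[
q(x')\le C_0q(x),\qquad c_\delta\,p(\xi)\le p(\xi')\le|\xi'|\le C_0\delta\,p(\xi).
\]
\end{lemma}

\begin{proof}
In this proof, $C$ and $c$ do not depend on $\delta$. Since $\fg$ annihilates no non-zero vector of $\fg^\ast/W$, we can choose $j$ with $p(\xi\circ\ad X_j)\ge c\,p(\xi)$. Let $t$, $t'$ be independent, with fixed smooth densities supported within $\delta^2$ of $\delta X_j$ and of $0$, respectively. Put
\[
z=\alpha_tx,\qquad z'=\alpha_{t'}x,\qquad y=zz'^\ast,\qquad T\xi=t\cdot\xi-t'\cdot\xi.
\]
The linear map $T$ sends each $W_k$ into $W_{k-1}$, and it is the transpose of $-\delta\ad X_j+O(\delta^2)$. So $\nm{T}\le C\delta$ and $p(T\xi)\ge c\delta\,p(\xi)$.

If $\eta$ is small, Lem.~\ref{equi} shows that $\bE\,z^\ast z$ and $\bE\,z'^\ast z'$ lie between $1/2$ and $3/2$. We have
\[
(P-T\xi)y=\bigl((P-t\cdot\xi)z\bigr)z'^\ast-z\bigl((P-t'\cdot\xi)z'\bigr)^\ast,
\]
and a similar Leibniz rule for $[e_i,y]$. By independence and Eq.~\ref{coad},
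\[
\bE\nm{y}_2^2\ge\tfrac14,\quad\bE\,q(y)^2\le Cq(x)^2,\quad\bE\nm{(P-T\xi)y}_2^2\le C\bigl(\nm{(P-\xi)x}_2^2+1\bigr).
\]
Markov's inequality now gives an outcome for which $x_1=y/\nm{y}_2$ and $\xi_1=T\xi$ satisfy $q(x_1)\le Cq(x)$ and $\nm{(P-\xi_1)x_1}_2\le C(\nm{(P-\xi)x}_2+1)$.

Perform this construction $n$ times, and write $p=p(\xi)$. We obtain a unit vector $x_n$ and a frequency $\xi_n=T_n\cdots T_1\xi$ with $q(x_n)\le Cq(x)$ and $\nm{(P-\xi_n)x_n}_2\le Cp^{3/4}$. Since $T_n\cdots T_1$ annihilates $W$,
\[
(c\delta)^np\le p(\xi_n)\le|\xi_n|\le(C\delta)^np.
\]
Now apply Lem.~\ref{window} to $x_n$ with $s=p^{-1/2}$, so that $E\le Cp$. By Markov's inequality, there are $\xi'$ and a unit vector $x'$ proportional to $(x_n)_{\xi'}$ with
\[
q(x')\le Cq(x),\qquad\nm{(P-\xi')x'}_2\le Cp^{1/2},\qquad|\xi'-\xi_n|\le Cp^{3/4}.
\]
If $p_0$ is large enough in terms of $\delta$, then $(x',\xi')$ is the required wave.
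\end{proof}

\begin{proof}[Proof of Thm.~\ref{margulis}]
Take $\eps$ from Lem.~\ref{box}. Fix $\delta$ with $C_0\delta<1$ and $C_0(C_0\delta)^{\eps/2}\le1$, and enlarge $p_0$ so that $c_\delta p_0\ge16$. Then Lem.~\ref{descent} does not increase $q(x)p(\xi)^{\eps/2}$. Start from a wave of Lem.~\ref{box} with $p(\xi)=L$ large. All its descendants have $q\le L^{-\eps/2}\le\eta$, so we may iterate until $p<p_0$. The last wave $(x_L,\xi_L)$ satisfies
\[
16\le p(\xi_L)\le|\xi_L|\le p_0/c_\delta,\qquad\nm{(P-\xi_L)x_L}_2\le|\xi_L|/2.
\]
Since $\tau(Px_L)=0$, it follows that $|\tau(x_L)|\le1/2$. The $x_L$ are bounded in $H^1$, so they have a limit point $x$ in $L^2(M)$ as $L\to\infty$. It is a unit vector with $q(x)=0$, and hence a scalar of modulus one. This contradicts $|\tau(x)|\le1/2$.
\end{proof}

When the frame commutes, the algebra can be identified by the argument familiar from ergodic actions of compact abelian groups~\cite{OPT}.

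\begin{proposition}\label{abelian}
If the $X_j$ commute, then $\cP\cong M_k(\bC)\otimes C^\infty(\bT^n_\theta)$. The action $\alpha$ is inner on the first factor, and on the second it is the standard action with spectrum a lattice $\Lambda\subset\fg^\ast$. In particular, $n\ne1$, and $\theta$ is irrational if $n=2$.
\end{proposition}

\begin{proof}
The $X_j$ commute with $\Delta$, so $L^2(M)$ is spanned by the finite-dimensional spaces $\cP_\xi=\{x\in\cP\mid Px=\xi x\}$. Write $1=\pi_1+\dots+\pi_k$ with $\pi_i$ minimal projections of $\cP_0$. A non-zero $v\in\pi_i\cP_\xi\pi_1$ has $v^\ast v\in\bC\pi_1$ and $vv^\ast\in\bC\pi_i$. Since $M$ is a factor, such a $v$ exists for each $i$ and some $\xi$. These elements give matrix units consisting of eigenvectors, and $\cP\cong M_k(\bC)\otimes\pi_1\cP\pi_1$.

For the same reason, each non-zero $\pi_1\cP_\xi\pi_1$ is spanned by a unitary of $\pi_1\cP\pi_1$. The corresponding $\xi$ form a discrete subgroup $\Lambda$, independent of the choice of $\pi_1$. By finiteness, $\pi_1\cP\pi_1$ consists of the rapidly decreasing series in these unitaries, and $\Lambda$ has rank $n$ because $\cP$ is $n$-dimensional. The last assertion follows from $Z=\bC$.
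\end{proof}

\subsection{The base manifold}

Let $\cP$ now be any connected framed algebra. Let $Y$ be the spectrum of the norm closure of $Z$, and let $\mu$ be the measure on $Y$ defined by $\tau$. The $\alpha_t$ act on $Y$ by $f(\alpha_ty)=(\alpha_tf)(y)$. The construction of charts below is modelled on Sussmann's orbit theorem~\cite{Su}.

\begin{proposition}\label{base}
The space $Y$ is a closed connected manifold with $Z=C^\infty(Y)$. The $X_j$ span its tangent spaces, the $\alpha_t$ generate a transitive group, and $\mu$ has a smooth positive density.
\end{proposition}

\begin{proof}
Fix $y\in Y$, and let $\Psi(s,t)=\alpha_{-s}\alpha_ty$. By Eq.~\ref{kernel}, $U(f_R)$ maps the unit ball of $C(Y)$ to a precompact, hence equicontinuous, set. So the image of $f_R(t)\,dt$ under $t\mapsto\alpha_ty'$ depends continuously on $y'$ in total variation. For $y'$ near $y$, the supports of the measures attached to $y'$ and to $y$ must therefore meet. Since $R$ is arbitrary, $\Psi$ maps every neighbourhood of $0\in\bR^{2n}$ onto a neighbourhood of $y$.

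Let $T_y$ be the real span of the functionals $f\mapsto(X_jf)(y)$ on $Z$, and let $r=\dim T_y$. By Lem.~\ref{flow}, $\dim T_{\Psi(s,t)}=r$, each $f\circ\Psi$ is smooth, and the derivative of $\Psi$ at $(s,t)$ takes values in $T_{\Psi(s,t)}$. At $0$ this derivative is onto. Choose self-adjoint $h=(h_1,\dots,h_r)\in Z^r$ separating the points of $T_y$. Then $h\circ\Psi$ is a submersion near $0$, so $h$ separates the points of $T_{\Psi(s,t)}$ there. Consequently, in a small box adapted to this submersion, every $f\circ\Psi$ with $f\in Z$ is a smooth function of $h\circ\Psi$. Thus $h$ maps a neighbourhood of $y$ homeomorphically onto an open subset of $\bR^r$, and every $f\in Z$ is smooth in this chart.

These charts make $Y$ a manifold. Smooth functional calculus and a partition of unity give $Z=C^\infty(Y)$, and $Y$ is connected because $\ker\Delta=\bC$. The orbits are open, so there is only one. Finally, $\mu$ is invariant under the flows of vector fields that span $TY$, so it has a smooth positive density.
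\end{proof}

\subsection{The fibres}

Let $r=\dim Y$ and $d=n-r$. The centre of $M$ is $L^\infty(Y)$, as one sees by applying $U(f_R)$. The centre-valued trace $x\mapsto x^\natural$ commutes with the automorphisms of Lem.~\ref{flow}, since these extend to $M$. Hence it commutes with $\Delta$ and maps $\cP$ onto $Z$. For $y\in Y$, let $B_y$ be the image of $\cP$ in the GNS representation of the trace $\tau_y(x)=x^\natural(y)$, with the quotient topology, and write $x(y)$ for the image of $x$. The elements of $\fL$ that vanish on $Z$ annihilate $\tau_y$ and descend to $B_y$.

Together with Thm.~\ref{margulis} and Prop.~\ref{base}, the following result proves Theorem~B.

\begin{theorem}\label{fibre}
Let $\cP$ be a connected $n$-dimensional framed algebra, let $y\in Y$, and let $B=B_y$. Then $y$ has a neighbourhood $U$ such that the ideal of elements of $\cP$ with compact support in $U$ is $C^\infty(U)$-linearly $\ast$-isomorphic to $C_c^\infty(U,B)$. Moreover, $B$ is a $d$-dimensional framed algebra with trivial centre, with frame induced by the $Z$-linear combinations of the $X_j$ that vanish on $Z$.
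\end{theorem}

\begin{proof}
Choose coordinates $t$ on a small ball $U$ centred at $y$. Choose $Z$-linear combinations $V_1,\dots,V_r,K_1,\dots,K_d\in\fL$ of the $X_j$, with matrix invertible on $U$, such that $V_i$ induces $\partial/\partial t_i$ on $U$ and $K_k$ vanishes on $Z$. The commutators $[K_k,K_l]\in\fL$ also vanish on $Z$, so the $K_k$ satisfy invariance and involutivity on $B$. Let $\beta_t=\exp\sum t_iV_i$, and define
\[
\hat x(t):=(\beta_tx)(y),\qquad x\in\cP,\ t\in U.
\]
This is a $\ast$-homomorphism into $C^\infty(U,B)$. It satisfies $\hat f=f|_U$ for $f\in Z$, and $\tau_y(\hat x(t))=x^\natural(t)$. So it is $L^2$-isometric on elements supported in $U$.

If $c\in C_c^\infty(U,\cP)$, we may substitute the central coordinate functions for $t$. To do so, expand $c(t)=\chi(t)\sum_ke^{ikt}c_k$ in a Fourier series, with $\chi\in C_c^\infty(U)$, and put $c^\flat=\sum_k\chi e^{ikt}c_k$. The series converges in $\cP$, and $\widehat{c^\flat}(t)=(\beta_tc(t))(y)$. Every element of $C_c^\infty(U,B)$ lifts to some $\tilde c\in C_c^\infty(U,\cP)$, as is the case for any quotient of Fr\'echet spaces~\cite[Chs.~43--44]{Tr}. Taking $c(t)=\beta_t^{-1}\tilde c(t)$ proves the first assertion. In particular, if $b\in B$ is central, then $\chi b\in Z$, so $b$ is a scalar.

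Next, make the same substitution, after a cut-off, in the coefficients of $\beta_t^{-1}\partial_i\beta_t$ and $\beta_t^{-1}K_k\beta_t$. This gives elements of $\fL$ that correspond to $\partial_i$ and $K_k$ near $y$, and that generate $\fL$ there. Adjoin to them the $\psi X_j$, for a suitable $\psi\in Z$ vanishing on a smaller ball $U'$ about $y$. We obtain a family as in Rem.~\ref{change} whose Laplacian on $U'$ is
\[
\Delta'=\textstyle\sum_i\partial_i^\ast\partial_i+\Delta_B,\qquad\Delta_B=-\sum_kK_k^2.
\]
Suppose that $b\in L^2(B)$ lies in the domain of every power of $\Delta_B^\ast$. For $\chi\in C_c^\infty(U')$, the vector $\chi b$ then lies in the domain of every power of $\Delta'^\ast$. By Rem.~\ref{change} it lies in $\cP$, so $b\in B$. In particular $\ker(1+\Delta_B^\ast)=0$, and $B$ satisfies finiteness.

Finally, let $N_B$ be the counting function of $\Delta_B$. The map $b\mapsto\chi b$ and the min-max principle give $N_B(R)\le N(CR)$ for large $R$. Conversely, cover $Y$ by finitely many translates of $U'$ under the transitive group of Prop.~\ref{base}, and choose a subordinate partition $\sum\chi_i^2=1$. The map $x\mapsto(\chi_ix)$ is isometric for the $L^2$-norms and bounded for the $H^1$-norms. By min-max again, $N(R)\le CR^rN_B(CR)$. So $B$ is summable and $d$-dimensional.
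\end{proof}

\begin{remark}
If $r=n$, then $\Delta_B=0$, so $B$ is a full matrix algebra; this is the almost-commutative case. By Prop.~\ref{abelian}, the case $r=n-1$ never occurs.
\end{remark}

\section{Surfaces}

We can now turn to real spectral triples of dimension two, for which no frame is given.

\subsection{Concrete and abstract surfaces}

Let us first describe the two concrete families of Theorem~A.

\begin{example}[Type I]
Let $\Sigma$ be a closed connected Riemannian spin $2$-orbifold, with spinor bundle $\cS$. Let $\cA\to\Sigma$ be an orbibundle of full matrix algebras with a $\ast$-connection $\nabla$. Take $A=C^\infty(\Sigma,\cA)$ and $H=L^2(\Sigma,\cS\otimes\cA)$. Let $D$ be the Dirac operator twisted by $\nabla$, and let $J$ be the product of the charge conjugation and the involution of $\cA$. When $\Sigma$ is a manifold, this is the Yang--Mills triple of Boeijink--van Suijlekom~\cite{BvS}, a twisting in the sense of~\cite{Ca13}.
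\end{example}

\begin{example}[Type II]
Let $B=M_k(\bC)\otimes C^\infty(\bT^2_\theta)$, with $\theta$ irrational and with a commuting frame $X_1,X_2$ as in Prop.~\ref{abelian}. Put $\partial=\frac12(X_1-iX_2)$ and $\db=\frac12(X_1+iX_2)$. Let a finite subgroup $\Gamma\subset U(1)$ act on $B$ by $\ast$-automorphisms, with $\zeta\circ\db=\zeta^{-2}\,\db\circ\zeta$, and let $B_m=\{b\mid\zeta(b)=\zeta^mb\text{ for }\zeta\in\Gamma\}$. Take $A=B_0$, let $H^\pm$ be the $L^2$-closure of $B_{\pm1}$, and put
\begin{equation}\label{dirac}
D=\begin{pmatrix}0&-\partial\\ \db&0\end{pmatrix},\qquad J(\xi,\eta)=(-\eta^\ast,\xi^\ast).
\end{equation}
The rotations $\zeta^2$ preserve the lattice $\Lambda$, so they have order $1$, $2$, $3$, $4$ or $6$.
\end{example}

For the abstract definition, fix a Dixmier trace and write $\ncint T=\Tr_\omega(T(1+D^2)^{-1})$. By an \emph{equivalence bimodule} we mean an $A$-bimodule $\cE$ with left and right Hermitian structures such that ${}_A(\xi,\eta)\zeta=\xi(\eta,\zeta)_A$, and with finite families satisfying $\sum{}_A(u_i,u_i)=1=\sum(u'_i,u'_i)_A$.

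\begin{definition}\label{surface}
A real spectral triple $(A,H,D,\gamma,J)$ of $KO$-dimension $2$ is a \emph{noncommutative spin surface} if the following hold:
\begin{enumerate}
\item {\bf Dimension}: $|D|$ has $O(R^2)$ eigenvalues in $[0,R]$, and $\ncint1\ne0$. We put $\tau(a)=\ncint a\big/\ncint1$.
\item {\bf Finiteness, multiplicity one and absolute continuity}: $\cE:=H^\infty\cap H^+$ is an equivalence bimodule, and $\ip{\xi,\eta}=\tau((\xi,\eta)_A)=\tau({}_A(\eta,\xi))$.
\item {\bf Centrality}: $\tilde A_J$ is the centre of $A$.
\item {\bf Connectedness}: If $[D,a]=0$, then $a\in\bC$.
\item {\bf Closedness}: $\ncint\gamma[D,a][D,b]=0$ for all $a,b\in A$.
\end{enumerate}
We speak of a \emph{weak} surface if, instead of (5), there is some $F\in A$ such that $\ncint\gamma[D,a][D,b]=\ncint F[a,b]$ for all $a,b\in A$.
\end{definition}

\begin{remark}
Condition (2) combines Connes's fifth axiom with the noncommutative form of the multiplicity hypothesis of~\cite[Thm.~1.2]{Con13}. Condition (3) is the condition $A=\tilde A_J$ of~\cite{Ca13} when $A$ is commutative, and is vacuous when the centre is trivial. Condition (5) is the closedness condition used in~\cite{RV,LRV}. Closed connected spin surfaces satisfy the definition, (5) being Stokes's theorem, and so do the standard triples on noncommutative tori. Thus both types occur.
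\end{remark}

\subsection{The frame bundle}

Let $(A,H,D,\gamma,J)$ be a weak surface. By (2), $\tau$ is a faithful trace on the norm closure of $A$. Let $Q=\bigoplus_{m\in\bZ}Q_m$ be the algebraic crossed product of $A$ by $\cE$ (cf.~\cite{AEE}). It is generated by $Q_0=A$ and the bimodules $Q_1=\cE$ and $Q_{-1}=\cE^\ast$, with the relations $\xi\eta^\ast={}_A(\xi,\eta)$ and $\xi^\ast\eta=(\xi,\eta)_A$.

For each $m$, the products $v_I\in Q_m$ of $|m|$ of the $u_i$, or of the $u_i'^\ast$, satisfy $\sum v_Iv_I^\ast=1$. Hence every right $A$-linear map $Q_m\to Q_l$ is left multiplication by a unique element of $Q_{l-m}$. Extend $\tau$ by zero on $Q_m$ for $m\ne0$. By (2), this is a faithful tracial state, and $Q$ acts by bounded operators in its GNS representation. Let $M$ be the weak closure. We identify $H^\pm$ with $L^2(Q_{\pm1})$, in such a way that $J\xi=\xi^\ast$ for $\xi\in\cE$.

\begin{proposition}\label{cartan}
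There is a derivation $\db$ of $Q$ of degree $-2$, with $\tau\circ\db=0$, such that $D$ and $J$ are given by Eq.~\ref{dirac}, where $\partial x:=(\db x^\ast)^\ast$. Define $\ast$-derivations by $X_1=\partial+\db$, $X_2=i(\partial-\db)$ and $X_3|_{Q_m}=im$. Then $F$ may be taken self-adjoint, and there is a self-adjoint $\kappa\in A$, central in $Q$, such that
\begin{equation}\label{structure}
[X_3,X_1]=2X_2,\qquad[X_3,X_2]=-2X_1,\qquad[X_1,X_2]=-2\kappa X_3+\ad(4iF).
\end{equation}
\end{proposition}

\begin{proof}
Define $\db$ on $Q_1$ to be $D$. Since $J^2=-1$ and $JD=DJ$, Eq.~\ref{dirac} holds. The symmetry of $D$ then reads
\begin{equation}\label{skew}
\tau((\db\xi)\eta)+\tau(\xi\,\db\eta)=0,\qquad\xi,\eta\in Q_1.
\end{equation}
By the order one condition, $[D,a]$ acts on $Q_1$ as multiplication by some $\db a\in Q_{-2}$. So the Leibniz rule holds for the products $ab$ and $a\xi$. Applying Eq.~\ref{skew} twice, we find
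\[
\tau(\db(\xi a)\eta)=-\tau(\xi\,\db(a\eta))+\tau(\xi(\db a)\eta)=\tau\bigl(((\db\xi)a+\xi\,\db a)\eta\bigr).
\]
So it holds for $\xi a$ as well; this is the role of the real structure.

For $\eta\in Q_{-1}$, the map $\xi\mapsto\db(\eta\xi)-\eta\,\db\xi$ on $Q_1$ is now right $A$-linear, and we define $\db\eta\in Q_{-3}$ to be the element implementing it. The Leibniz rule for $a\eta$, $\eta a$ and $\xi\eta$ follows on multiplying on the right by $\zeta\in Q_1$ and expanding $\db$ of the triple product in two ways. Thus $\db$ respects the relations of $Q$ and extends to a derivation. By Eq.~\ref{skew}, $\tau\circ\db=0$, so the formal adjoint of $\db$ is $-\partial$.

For $a\in A$ we have $\ncint\gamma a=0$. Indeed, $D(1+D^2)^{-1/2}$ anticommutes with $\gamma$, and modulo compact operators it has square $1$ and commutes with $a$. Since $[D,a][D,b]=\operatorname{diag}(-\partial a\,\db b,-\db a\,\partial b)$, weak closedness becomes
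\[
\tfrac12\tau(a[\partial,\db]b)=\tau(F[a,b])=-\tau(a[F,b]).
\]
So $[\partial,\db]=-2\ad F$ on $A$. Applying the involution shows that we may replace $F$ by its real part. The derivation $[\partial,\db]+2\ad F$ is symmetric and vanishes on $A$. On $Q_1$ it is therefore multiplication by a self-adjoint element $\kappa$ of the centre of $A$. By (3), $\kappa$ is central in $Q$, and hence
\begin{equation}\label{weitz}
[\partial,\db]=m\kappa-2\ad F\quad\text{on }Q_m.
\end{equation}
Eq.~\ref{structure} follows.
\end{proof}

In particular, Eq.~\ref{sob} holds on $Q$. Let $\cP$ be the completion of $Q$ for the norms $\nm{\cdot}_{(k)}$.

\begin{proposition}\label{framebundle}
$\cP$ is a connected $3$-dimensional framed algebra, and its subspace of degree $m$ is $Q_m$.
\end{proposition}

\begin{proof}
We begin with finiteness. By Eq.~\ref{weitz}, on each $Q_m$ the operators $\Delta$, $4\db^\ast\db$ and $4\partial^\ast\partial$ differ by operators of order zero. So the Sobolev norms on $Q_1$ are equivalent to the graph norms of the powers of $D$. Using the family $v_I\in Q_{m-1}$, define an isometry $V:Q_m\to Q_1^l$ by $Vx=(v_I^\ast x)_I$, and let $\pi=VV^\ast\in M_l(A)$. The symmetric operator
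\[
V\Delta V^\ast+(1-\pi)\Delta(1-\pi)
\]
on $Q_1^l$ commutes with $\pi$, and differs from $4D^2$ by an operator of order one. By the Kato--Rellich theorem it is self-adjoint on $\dom D^2$, and by induction its smooth vectors are those of $D$. Hence $\Delta$ is essentially self-adjoint on $Q_m$, with smooth vectors $Q_m$ and with counting function $N_m(R)=O(R^2)$ for each fixed $m$. The same holds for $\db^\ast\db$ and $\partial^\ast\partial$. It follows that $\cP=\bigcap_k\dom\Delta^k$, with $Q_m$ as its subspace of degree $m$.

Next we show that $\cP$ is a subalgebra of $M$. By the closed graph theorem, $\nm{a}\le C\nm{(1+\Delta)^ka}_2$ on $A$ for some $k$. Composing this with the dual inequality gives $\nm{a}\le C\nm{(1+\Delta)^{2k}a}_1$. For $x\in Q_m$, the Leibniz rule now yields $\nm{x}^2=\nm{x^\ast x}\le C\nm{x}_{(4k)}^2$, with $C$ independent of $m$. Since $\Delta\ge m^2$ on $Q_m$, summing over $m$ gives $\nm{x}\le C\nm{x}_{(4k+1)}$ on $Q$. So the product and the derivations extend to $\cP\subset M$.

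For summability, let $x_i\in Q_m$ be orthonormal eigenvectors of $\Delta$ with eigenvalues at most $R^2$. Then $|m|\le R$. The column $(v_I^\ast)$, with $v_I\in Q_m$, is a product of $|m|$ isometries, so its derivatives have norm at most $C|m|$. Hence $\sum_I\nm{v_I^\ast x_i}_2^2=1$ and $\sum_I\nm{P(v_I^\ast x_i)}_2^2\le CR^2$. Let $a_k$ be orthonormal eigenvectors spanning the spectral subspace of $A$ for $[0,2CR^2]$. By Markov's and Bessel's inequalities,
\[
\tfrac12N_m(R)\le\sum_{i,I,k}|\ip{v_Ia_k,x_i}|^2\le\sum_{I,k}\nm{v_Ia_k}_2^2\le\sum_k\nm{a_k}^2.
\]
The right side is bounded by a polynomial in $R$ that does not depend on $m$.

For the dimension, note that $\partial^\ast\partial$ on $Q_m$ and $\db^\ast\db=\partial\partial^\ast$ on $Q_{m+2}$ have the same non-zero eigenvalues, with multiplicity. By Eq.~\ref{weitz} and min-max, for $m\ge1$ the $j$th eigenvalues of $\db^\ast\db$ and $\partial^\ast\partial$ on $Q_m$ differ by at most $Cm$. So the eigenvalues of $D^2|_{H^+}$ in $(R^2/4,R^2]$ can be followed injectively through all odd $m\le cR$, moving by at most $R^2/8$ in all. If $\nu(R)$ is the number of these eigenvalues, then $N(3R)\ge cR\,\nu(R)$ for large $R$. As $\ncint1\ne0$, $\nu(R)$ is not $o(R^2)$. So $\cP$ is $3$-dimensional.

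Finally, an element of $\ker\Delta$ lies in $A$ and commutes with $D$, so it is a scalar.
\end{proof}

\subsection{Uniformisation}

The following is the precise form of Theorem~A.

\begin{theorem}\label{main}
A noncommutative spin surface is unitarily equivalent to a triple of type~I with flat connection, or to a triple of type~II.

For a weak surface the same holds with two changes. In type~I the connection is arbitrary. In type~II, $B$ is replaced by a $2$-dimensional framed algebra with trivial centre in which $[X_1,X_2]$ is inner.
\end{theorem}

\begin{proof}
Apply Theorem~B to the algebra $\cP$ of Prop.~\ref{framebundle}. We obtain a closed connected manifold $Y$ of dimension $r\le3$, and a fibre $B$ with a nilpotent Lie algebra $\fg$ of dimension $3-r$. The derivation $X_3$ generates an action of $U(1)$ on $\cP$ and on $Y$.

If $r=0$, then the $X_j$ form a basis of $\fg$, and $\ad X_3$ has the eigenvalues $\pm2i$ by Eq.~\ref{structure}. This contradicts nilpotency. The case $r=2$ is excluded by Prop.~\ref{abelian}.

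Suppose that $r=1$. An action of $U(1)$ on a circle is trivial or transitive. If it were trivial, all the $X_j$ would vanish on $Y$ by Eq.~\ref{structure}. So it is transitive, and the invariant function $\kappa$ is constant. Modulo inner derivations, Eq.~\ref{structure} then defines one of the Lie algebras $\mathfrak{su}(2)$, $\mathfrak{sl}_2(\bR)$ and $\mathfrak{e}(2)$. The stabiliser of a point $y\in Y$ in this Lie algebra is two-dimensional and maps onto $\fg$, so it is abelian. This forces $\kappa=0$, and the stabiliser is the span of $X_1$ and $X_2$. Hence $X_1$ and $X_2$ vanish on $Z$ and induce the frame of $B=B_y$.

Let $\Gamma$ be the stabiliser of $y$ in $U(1)$. Trivialising as in Thm.~\ref{fibre} along the flow of $X_3$, we identify $\cP$ with the algebra of smooth $\Gamma$-equivariant functions $U(1)\to B$. Evaluation at $y$ therefore maps $Q_m$ isometrically onto $B_m$, and respects products, adjoints, $\partial$ and $\db$. If $F=0$, then $X_1$ and $X_2$ commute, and Prop.~\ref{abelian} identifies $B$. This is type~II.

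Finally, suppose that $r=3$. Then $\cP$ consists of the sections of a bundle of full matrix algebras, the $X_j$ form a frame of $TY$, and $U(1)$ acts locally freely. By Eq.~\ref{structure}, $\zeta\in U(1)$ rotates the pair $X_1,X_2$ through twice its argument, and $[X_1,X_2]$ is tangent to the orbits. So $\Sigma=Y/U(1)$ is a closed oriented orbifold, with a metric for which $\frac12X_1,\frac12X_2$ project to orthonormal frames. These frames identify $Y/\{\pm1\}$ with the oriented orthonormal frame bundle of $\Sigma$, and the span of $X_1,X_2$ with the Levi-Civita connection.

The element $-1$ preserves the frame of $TY$, so it acts on $Y$ freely or trivially. Suppose that it acts trivially. Then it acts on each fibre by conjugation with a self-adjoint unitary $w$, unique up to sign. Near a principal orbit we may choose $w$ smoothly on a slice, extend it invariantly, and multiply by an invariant cut-off. This gives a non-zero central element $z$ of $A$ that anticommutes with $Q_1$. By centrality $zQ_1=0$, so $z=0$, a contradiction.

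Hence $-1$ acts freely, and $Y$ is a spin structure on $\Sigma$. The derivations $X_j$ define an invariant $\ast$-connection on the bundle of matrix algebras, for which the action of $U(1)$ is parallel transport. So bundle and connection descend to a pair $(\cA,\nabla)$ on $\Sigma$. By Eq.~\ref{structure}, the curvature of $\nabla$ is a multiple of $\ad F$. The spaces $Q_0$ and $Q_{\pm1}$ are the sections of $\cA$ and of $\cS^\pm\otimes\cA$, and Eq.~\ref{dirac} is the usual expression of the twisted Dirac operator and charge conjugation on the spin frame bundle. This is type~I.
\end{proof}

In type~I, $\kappa$ is a non-zero constant multiple of the Gauss curvature, and the centre of $A$ is infinite-dimensional. We can therefore answer the question raised in the introduction.

\begin{corollary}
A weak surface whose curvature $\kappa$ is not identically zero is of type~I. The algebra of a noncommutative spin surface with trivial centre is the fixed point algebra of a finite cyclic group acting on $M_k(\bC)\otimes C^\infty(\bT^2_\theta)$, with $\theta$ irrational.
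\end{corollary}

\end{document}
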